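\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath,mathtools}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\ii}{\mathrm i}
\newcommand{\F}{\mathbb F}

\title{Real equiangular line systems of quadratic size and \\ mutually unbiased bases in dimension $5\cdot 2^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that $\mathbb C^d$ has more than $d/320$ mutually unbiased bases when $d=5\cdot 2^n$ and $n\geqslant 17$; tensor products give only six.
Thus the number of such bases can grow linearly along dimensions that are not prime powers.
The proof twists the Kerdock construction that underlies De~Caen's equiangular lines.
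For each fixed odd $u\geqslant 3$ and all large $a=2^ju+1$, it also yields $\Omega(a^4)$ real equiangular lines with angle $\arccos(1/a)$ in dimension less than $7a^2/6$.
\end{abstract}

\section{Introduction}

Lines through the origin of $\mathbb R^d$ are \textbf{equiangular} if every two of them meet at the same angle.
Write $N(d)$ for the largest possible number of such lines, and $N_\alpha(d)$ for the largest number with angle $\arccos(\alpha)$.
Two upper bounds go back to Lemmens and Seidel~\cite{LS}: Gerzon's bound $N(d)\leqslant d(d+1)/2$, and the relative bound
\begin{equation}\label{eq:relative}
N_{1/a}(d)\leqslant \frac{d(a^2-1)}{a^2-d}\qquad\text{for } d<a^2.
\end{equation}
Low dimensions are now well understood.
Greaves and Syatriadi~\cite{GS} proved that $N(18)\leqslant 59$, and a recent preprint of Djaljapayan, Liao, and Yu~\cite{DLY} gives $N(18)=57$, $N(19)=72$, and $N(20)=90$, which completes the list of values for $d\leqslant 41$.

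In high dimensions, the quadratic growth of $N(d)$ rests on a single construction.
De~Caen~\cite{deCaen} found $2(d+1)^2/9$ equiangular lines in dimension $d=3\cdot 2^{2j-1}-1$.
His systems and their variants~\cite{GKMS,JW} come from Kerdock codes and have $\alpha=1/(2^j+1)$.
It is natural to ask whether line systems of quadratic size must be tied to prime powers in this way.
Our first result allows an arbitrary fixed odd factor.

\begin{thm}\label{thm:real}
Let $u\geqslant 3$ be odd and let $a=2^ju+1$, where $2^j>4u$. Then
\[
N_{1/a}(d)>\frac{(a-1)^4}{4u^3}\qquad\text{for all } d\geqslant \frac76(a-1)^2.
\]
\end{thm}

For fixed $u$ and $d=O(a^2)$, this order of magnitude is optimal by Gerzon's bound.
The dimension is optimal to within a factor $7/6+o(1)$, since \eqref{eq:relative} permits at most $a^2/\varepsilon$ lines when $d\leqslant(1-\varepsilon)a^2$.

The same question is a well-known problem for the objects from which De~Caen's lines are built.
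Orthonormal bases of $\mathbb C^d$ are \textbf{mutually unbiased} if $|\langle \mathbf v,\mathbf w\rangle|=1/\sqrt d$ whenever $\mathbf v$ and $\mathbf w$ belong to different bases.
Write $B(d)$ for the largest possible number of such bases.
Then $B(d)\leqslant d+1$, with equality when $d$ is a prime power~\cite{CCKS,WF}.
For other $d$, two general constructions are standard (see the survey~\cite{MW}).
Tensor products give the \textbf{product bound} $B(d)\geqslant p^e+1$, where $p^e$ is the smallest of the prime powers in the factorisation of $d$~\cite{KR}.
When $d$ is a square, Wocjan and Beth~\cite{WB} obtain unbiased bases from orthogonal Latin squares.
If $d$ is not a prime power, neither construction can give more than $\sqrt d+1$ bases.
Moreover, bases obtained by partitioning a nice error basis never beat the product bound~\cite{ACW}, and a computer-assisted proof that the product bound is sharp for $d=6$ has been announced~\cite{OAI}.

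Our main result shows that $B(d)$ can be within a constant factor of $d+1$ while the product bound stays constant.

\begin{thm}\label{thm:mub}
For every $n\geqslant 17$, we have
\[
B(5\cdot 2^n)\geqslant 2^{n-6}+1.
\]
More generally, let $j_1,\dots,j_s$ be positive integers with sum $J$, and let $k=(4^{j_1}+1)\cdots(4^{j_s}+1)$.
Then $B(k\cdot 2^n)\geqslant 2^{n-2J-4s}+1$ for every $n\geqslant 6J+11s$.
\end{thm}

To our knowledge, this is the first linear lower bound for $B(d)$, and indeed the first exceeding $\sqrt d+1$, on an infinite set of dimensions that are not prime powers.
Table~\ref{tab:bounds} lists the first few families.
The bases are explicit: one is the standard basis, and the vectors of the others have entries in $\{\pm1,\pm\ii\}$ before normalisation.

\begin{table}[ht]
\begin{center}
\setlength{\tabcolsep}{5pt}
\begin{tabular}{c|ccccc}
$k$ & $5$ & $17$ & $25$ & $65$ & $85$ \\ \hline
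product bound & $6$ & $18$ & $26$ & $6$ & $6$ \\
Theorem~\ref{thm:mub} & $2^{n-6}+1$ & $2^{n-8}+1$ & $2^{n-12}+1$ & $2^{n-10}+1$ & $2^{n-14}+1$ \\
range & $n\geqslant17$ & $n\geqslant23$ & $n\geqslant34$ & $n\geqslant29$ & $n\geqslant40$
\end{tabular}
\end{center}
\caption{Lower bounds for $B(k\cdot 2^n)$.}
\label{tab:bounds}
\end{table}

Both theorems start from the Kerdock bases of $\mathbb C^q$, where $q=2^m$, whose vectors are indexed by a Galois ring~\cite{CCKS,HKCSS,KR}.
We concatenate a bounded number of copies of these vectors, multiplying the index in each copy by a unit congruent to $1$ modulo $2$.
Every inner product then factors as a Kerdock inner product times an entry of a matrix of bounded size.
It remains to make those entries equal in modulus, which is a finite problem.
For the first family of Theorem~\ref{thm:mub}, the entries are $\pm16\pm8\ii$, and the factor $5$ comes from $16^2+8^2=5\cdot 2^6$.
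We stress that Theorem~\ref{thm:real} concerns prescribed angles: we do not improve De~Caen's constant $2/9$.

The paper is organised as follows.
In Section~\ref{sec:twist}, we describe the construction and reduce it to finding what we call a seed.
In Section~\ref{sec:real}, we give a real seed and prove Theorem~\ref{thm:real}.
In Section~\ref{sec:mub}, we obtain seeds from Hadamard matrices, prove Theorem~\ref{thm:mub}, and record the limits of the method.

\section{Twisting the Kerdock bases}
\label{sec:twist}

\subsection{Gauss sums over a Galois ring}

Throughout, $q=2^m$, and $\tr\colon\F_q\to\F_2$ is the trace.
Let $R$ be the Galois ring of characteristic $4$ with $q^2$ elements, so that $R/2R=\F_q$ and the units of $R$ are the elements outside $2R$.
Denote by $\hat x\in R$ the Teichm\"uller lift of $x\in\F_q$.
We use the following standard facts~\cite{HKCSS}.
\begin{itemize}
\item Each element of $R$ can be written uniquely as $\hat x+2\hat y$, where $x,y\in\F_q$.
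\item We have $\widehat{xy}=\hat x\hat y$ and $\widehat{x+y}=\hat x+\hat y+2\widehat{\sqrt{xy}}$.
\item The trace $\Tr\colon R\to\mathbb Z/4\mathbb Z$ is additive and reduces to $\tr$ modulo $2$.
\end{itemize}
Set $T(x)\coloneqq\Tr(\hat x)$.
Since $\tr(x^2)=\tr(x)$, these facts give
\begin{equation}\label{eq:T}
T(x+y)=T(x)+T(y)+2\tr(xy).
\end{equation}
For $z\in R$ and $\beta,\lambda\in\F_q$, define
\[
\Gamma(z)\coloneqq\sum_{t\in\F_q}\ii^{\Tr(z\hat t)}
\qquad\text{and}\qquad
\chi_\beta(\lambda)\coloneqq\ii^{-T(\lambda)}(-1)^{\tr(\beta\lambda)}.
\]
By \eqref{eq:T}, we have
\begin{equation}\label{eq:chi}
\chi_\beta(\kappa+\lambda)=(-1)^{\tr(\kappa\lambda)}\chi_\beta(\kappa)\chi_\beta(\lambda)=\chi_\beta(\kappa)\chi_{\beta+\kappa}(\lambda).
\end{equation}

The evaluation of $\Gamma$ is classical; Yamamoto and Yamada~\cite{YY} used such sums to construct difference sets.
We include the proof.

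\begin{lem}\label{lem:gauss}
Let $z\in R$.
\begin{itemize}
\item[(i)] We have $\Gamma(0)=q$, and $\Gamma(z)=0$ if $z\in 2R\setminus\{0\}$.
\item[(ii)] If $z$ is a unit, then $|\Gamma(z)|^2=q$, and there exists $\beta\in\F_q$ such that
\[
\Gamma\big((1+2\hat\lambda)z\big)=\Gamma(z)\chi_\beta(\lambda)\qquad\text{for all }\lambda\in\F_q.
\]
\end{itemize}
\end{lem}
\begin{proof}
Part (i) holds because $\Gamma(2\hat y)=\sum_t(-1)^{\tr(yt)}$.
For (ii), write $z=\hat c(1+2\hat\beta)$ with $c\ne0$.
Replacing $t$ by $t/c$ and applying \eqref{eq:T}, we obtain
\[
\Gamma(z)=\sum_t\ii^{T(t)+2\tr(\beta t)}=\sum_t\ii^{T(t+\beta)-T(\beta)}=\ii^{-T(\beta)}\Gamma(1).
\]
Furthermore,
\[
|\Gamma(1)|^2=\sum_{s,t}\ii^{T(s+t)-T(t)}=\sum_s\ii^{T(s)}\sum_t(-1)^{\tr(st)}=q.
\]
Multiplying $z$ by $1+2\hat\lambda$ fixes $c$ and replaces $\beta$ by $\beta+\lambda$.
Hence it multiplies $\Gamma(z)$ by $\ii^{T(\beta)-T(\beta+\lambda)}=\chi_\beta(\lambda)$.
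\end{proof}

\subsection{Seeds}

Now we introduce the finite datum that the construction requires.

\begin{dfn}\label{dfn:seed}
A \textbf{seed} with parameters $(M,K,\nu,\rho)$, where $\nu,\rho>0$, is a real $M\times K$ matrix $W$ whose columns carry \textbf{labels} $\lambda_1,\dots,\lambda_K\in\F_q$, such that
\begin{itemize}
\item[(i)] $WW^{\mathsf T}=\nu I$,
\item[(ii)] for every $\beta\in\F_q$, every entry of
\[
E(\beta)\coloneqq W\diag\big(\chi_\beta(\lambda_1),\dots,\chi_\beta(\lambda_K)\big)W^{\mathsf T}
\]
has modulus $\rho$.
\end{itemize}
The seed is \textbf{real} if every $E(\beta)$ is real.
It is a \textbf{Hadamard seed of order $K$} if its parameters are $(K,K,K,\sqrt K)$ and the entries of $W$ are $\pm1$.
\end{dfn}

Given a seed, an element $z\in R$, and a row index $g$, define $\mathbf v_{z,g}\in\mathbb C^{Kq}$ by
\begin{equation}\label{eq:vectors}
\mathbf v_{z,g}(h,t)\coloneqq W_{gh}\,\ii^{\Tr((1+2\hat\lambda_h)z\hat t)}\qquad(1\leqslant h\leqslant K,\ t\in\F_q).
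\end{equation}
The \textbf{class} of $\mathbf v_{z,g}$ is the coset $z+2R$.
There are $q$ classes, and each contains $Mq$ vectors.

\begin{prop}\label{prop:main}
The vectors \eqref{eq:vectors} have squared length $\nu q$, and the vectors in each class are pairwise orthogonal.
If $z-z'\notin2R$, then
\[
\langle\mathbf v_{z,g},\mathbf v_{z',g'}\rangle=\Gamma(z-z')\,E(\beta)_{gg'}
\]
for some $\beta\in\F_q$.
In particular, this inner product has modulus $\rho\sqrt q$.
\end{prop}
\begin{proof}
Summing over $t$ first gives
\[
\langle\mathbf v_{z,g},\mathbf v_{z',g'}\rangle=\sum_{h=1}^KW_{gh}W_{g'h}\,\Gamma\big((1+2\hat\lambda_h)(z-z')\big).
\]
If $z-z'\in2R$, then $(1+2\hat\lambda_h)(z-z')=z-z'$ for each $h$.
The sum is then $\Gamma(z-z')(WW^{\mathsf T})_{gg'}$, and Lemma~\ref{lem:gauss}(i) gives the first assertion.
Otherwise $z-z'$ is a unit, and Lemma~\ref{lem:gauss}(ii) gives the rest.
\end{proof}

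\begin{cor}\label{cor:mub}
If there is a Hadamard seed of order $K$ with labels in $\F_q$, then $B(Kq)\geqslant q+1$.
\end{cor}
\begin{proof}
Divide the vectors \eqref{eq:vectors} by $\sqrt{Kq}$.
Each class becomes an orthonormal basis of $\mathbb C^{Kq}$, and inner products between different classes have modulus $\sqrt{Kq}/(Kq)=1/\sqrt{Kq}$.
Every coordinate also has modulus $1/\sqrt{Kq}$, so we may add the standard basis.
\end{proof}

\subsection{Hyperbolic maps}

Our labels will come from subspaces on which $T$ has a simple form.
Call an $\F_2$-linear map $\phi\colon\F_2^r\times\F_2^r\to\F_q$ \textbf{hyperbolic of index $r$} if
\[
T(\phi(c,\eta))=2(c\cdot\eta)\qquad\text{for all }c,\eta\in\F_2^r.
\]
Keeping only the first $r'$ coordinates of $c$ and of $\eta$ gives a hyperbolic map of any index $r'\leqslant r$.

The field $\F_q$ has a \textbf{self-dual basis} over $\F_2$, that is, a basis that is orthonormal for the form $\tr(xy)$~\cite{SL}.
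We fix one.

\begin{lem}\label{lem:hyperbolic}
Let $V$ be the span of $2r+3$ elements of the self-dual basis.
Then there is a hyperbolic map of index $r$ with image in $V$, and there is an element $\kappa\in V$ for which $T(\kappa)$ is odd.
\end{lem}
\begin{proof}
Each basis element $\kappa$ satisfies $\tr(\kappa)=\tr(\kappa^2)=1$, so $T(\kappa)$ is odd.
Let $V_0\subset V$ consist of the sums of an even number of basis elements.
Since $2r+3$ is odd, $\tr(xy)$ is nondegenerate on $V_0$.
On $V_0$ we have $T=2Q$, where, by \eqref{eq:T}, $Q\colon V_0\to\F_2$ is a quadratic form with polar form $\tr(xy)$.
A nondegenerate quadratic space of dimension $2r+2$ over $\F_2$ has Witt index at least $r$.
Thus $V_0$ contains an orthogonal sum of $r$ hyperbolic planes, on which $Q$ takes the form $c\cdot\eta$.
\end{proof}

The next lemma is the computation behind the Maiorana--McFarland construction of bent functions~\cite{McF}.

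\begin{lem}\label{lem:sum}
Let $\phi$ be hyperbolic of index $r$, let $\beta\in\F_q$, and let $e\in\F_2^r$.
Then
\[
\sum_{\eta\in\F_2^r}(-1)^{e\cdot\eta}\chi_\beta(\phi(c,\eta))
\]
equals $\pm2^r$ for exactly one $c\in\F_2^r$ and vanishes for all other $c$.
\end{lem}
\begin{proof}
By linearity, there exist $x,y\in\F_2^r$ such that $\tr(\beta\phi(c,\eta))=x\cdot c+y\cdot\eta$.
The sum is therefore $(-1)^{x\cdot c}\sum_\eta(-1)^{(c+e+y)\cdot\eta}$.
\end{proof}

\section{Real equiangular lines}
\label{sec:real}

In this section, we prove Theorem~\ref{thm:real}.
Only one value of $c$ survives in Lemma~\ref{lem:sum}, so different values of $c$ can be treated independently.
We use this freedom to increase $\nu$ without changing $\rho$.

\begin{lem}\label{lem:realseed}
Let $r\geqslant1$, $0\leqslant b\leqslant2^r$, and $m\geqslant2r+5$.
Then there is a real seed with parameters
\[
M=2^r,\qquad K=2^r(2^r+3b),\qquad \nu=2^r(2^r+b),\qquad \rho=2^r.
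\]
\end{lem}
\begin{proof}
By Lemma~\ref{lem:hyperbolic}, there is a hyperbolic map of index $r+1$.
Splitting off the last coordinates gives hyperbolic maps $\phi$ and $\psi$ of indices $r$ and $1$.
By \eqref{eq:T}, their images are orthogonal for the form $\tr(xy)$.

Choose a $b$-subset $\mathcal C$ of $\F_2^r$.
Index the rows of $W$ by $g\in\F_2^r$ and, for each $c,\eta\in\F_2^r$, take the following columns.
\begin{itemize}
\item If $c\notin\mathcal C$, one column with entries $(-1)^{g\cdot\eta}$ and label $\phi(c,\eta)$.
\item If $c\in\mathcal C$, four columns with entries $(-1)^{g\cdot\eta}/\sqrt2$ and labels $\phi(c,\eta)+\psi(\gamma,\xi)$, where $\gamma,\xi\in\F_2$.
\end{itemize}
There are $2^r(2^r+3b)$ columns, and summing over $\eta$ shows that $WW^{\mathsf T}=2^r(2^r+b)I$.

Fix $\beta\in\F_q$.
By Lemma~\ref{lem:sum}, the number $\sigma\coloneqq\frac12\sum_{\gamma,\xi}\chi_\beta(\psi(\gamma,\xi))$ is $\pm1$.
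Set $\sigma_c=\sigma$ for $c\in\mathcal C$ and $\sigma_c=1$ otherwise.
Using \eqref{eq:chi} and then Lemma~\ref{lem:sum} again, we find that
\[
E(\beta)_{gg'}=\sum_c\sigma_c\sum_\eta(-1)^{(g+g')\cdot\eta}\chi_\beta(\phi(c,\eta))=\pm2^r.\qedhere
\]
\end{proof}

To pass to equiangular lines, we add one coordinate for each class, following~\cite{deCaen,GKMS}.

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Write $u=2^r+b$ with $0<b<2^r$, and set $m=2j-1$.
Since $2^j>4u$, we have $j\geqslant r+3$, so $m\geqslant2r+5$.
Note that $q=(a-1)^2/(2u^2)$.

Take the seed of Lemma~\ref{lem:realseed}, for which $\nu=2^ru$.
Regard $\mathbb C^{Kq}$ as $\mathbb R^{2Kq}$ with inner product $\operatorname{Re}\langle\cdot,\cdot\rangle$.
Consider the $2^{r+1}q^2$ vectors $\mathbf v_{z,g}$ and $\ii\mathbf v_{z,g}$, assigning both to the class $z+2R$.
By Proposition~\ref{prop:main}, they have squared length $2^ruq$, and those in the same class are pairwise orthogonal.

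If $z$ is a unit, then $\Gamma(z)$ is a Gaussian integer of norm $2^m$, and hence a power of $\ii$ times $(1+\ii)^m$.
Since $m$ is odd, its real and imaginary parts both have modulus $\sqrt{q/2}$.
The seed is real, so vectors in different classes have inner product $\pm2^r\sqrt{q/2}$.
Rescale so that these inner products become $\pm1$.
The squared length is then $u\sqrt{2q}=a-1$.

Now append to each vector the standard basis vector of $\mathbb R^q$ indexed by its class.
The resulting vectors have squared length $a$ and pairwise inner products $\pm1$.
They span
\[
2^{r+1}q^2>uq^2=\frac{(a-1)^4}{4u^3}
\]
equiangular lines with angle $\arccos(1/a)$ in dimension $(2K+1)q$.
Finally, we have $8K=9u^2-(2^r-3b)^2\leqslant9u^2-1$.
Since $u\geqslant3$, it follows that
\[
(2K+1)q\leqslant\frac{9u^2+3}{8u^2}(a-1)^2\leqslant\frac76(a-1)^2.\qedhere
\]
\end{proof}

\section{Mutually unbiased bases}
\label{sec:mub}

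In this section, we prove Theorem~\ref{thm:mub}.
By Corollary~\ref{cor:mub}, we need Hadamard seeds whose order is not a power of $2$.

\subsection{A Hadamard seed}

We split the columns of a Hadamard matrix into two parts of different sizes.
One part will supply the real part of each entry of $E(\beta)$, and the other will supply the imaginary part.
We require the following theorem of Turyn; the family $5\cdot2^n$ uses only a Hadamard matrix of order $20$.

\begin{thm}[\cite{Turyn}]\label{thm:turyn}
For every integer $e\geqslant0$, there is a real Hadamard matrix of order $4(2^e+1)$.
\end{thm}

\begin{lem}\label{lem:hadseed}
Let $j\geqslant1$, and let $V$ be the span of $4j+7$ elements of the self-dual basis.
Then there is a Hadamard seed of order $4^{j+2}(4^j+1)$ with labels in $V$.
\end{lem}
\begin{proof}
Set $r=2j+2$ and $L=2^r$.
By Theorem~\ref{thm:turyn}, there is a Hadamard matrix $H=\begin{bmatrix}H_0&H_1\end{bmatrix}$ of order $L+4$.
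Here $H_0$ has $L$ columns, indexed by $c\in\F_2^r$, and $H_1$ has four columns, indexed by $\gamma\in\F_2^2$.
Let $W$ be the Kronecker product of the matrix $\big((-1)^{e\cdot\eta}\big)_{e,\eta\in\F_2^r}$ with $H$.
Then $W$ is a Hadamard matrix of order
\[
K=L(L+4)=4^{j+2}(4^j+1).
\]
Its rows are indexed by pairs $(e,g)$, where $g$ indexes a row of $H$.
Its columns are of two kinds, with entries
\[
W_{(e,g),(\eta,c)}=(-1)^{e\cdot\eta}H_0(g,c)
\qquad\text{and}\qquad
W_{(e,g),(\eta,\gamma)}=(-1)^{e\cdot\eta}H_1(g,\gamma).
\]

Since $4j+7=2r+3$, Lemma~\ref{lem:hyperbolic} provides an element $\kappa\in V$ with $T(\kappa)$ odd, and hyperbolic maps $\phi$ and $\psi$ into $V$ of indices $r$ and $j+2$.
(We may take $\psi$ to be a restriction of $\phi$.)
Write each $\eta\in\F_2^r$ as $(\eta_1,\eta_2)$, where $\eta_1\in\F_2^{j+2}$ and $\eta_2\in\F_2^j$.
Note that $(\eta_2,\gamma)\in\F_2^{j+2}$.
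Label the columns of $W$ by
\[
(\eta,c)\mapsto\phi(c,\eta)
\qquad\text{and}\qquad
(\eta,\gamma)\mapsto\kappa+\psi\big((\eta_2,\gamma),\eta_1\big).
\]

Fix $\beta\in\F_q$ and two rows $(e,g)$ and $(e',g')$, not necessarily distinct.
Set $f=e+e'$ and split it as $(f_1,f_2)$ in the same way as $\eta$.
The columns of the first kind contribute
\[
\sum_cH_0(g,c)H_0(g',c)\sum_\eta(-1)^{f\cdot\eta}\chi_\beta(\phi(c,\eta))
\]
to the corresponding entry of $E(\beta)$.
By Lemma~\ref{lem:sum}, this equals $\pm L$.
By \eqref{eq:chi}, the columns of the second kind contribute
\[
\chi_\beta(\kappa)\sum_{\eta_2,\gamma}(-1)^{f_2\cdot\eta_2}H_1(g,\gamma)H_1(g',\gamma)
\sum_{\eta_1}(-1)^{f_1\cdot\eta_1}\chi_{\beta+\kappa}\Big(\psi\big((\eta_2,\gamma),\eta_1\big)\Big).
\]
By Lemma~\ref{lem:sum}, the inner sum equals $\pm2^{j+2}$ for exactly one pair $(\eta_2,\gamma)$ and vanishes for the others.
Since $T(\kappa)$ is odd, we have $\chi_\beta(\kappa)=\pm\ii$.
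Therefore every entry of $E(\beta)$ has the form $\pm L\pm2^{j+2}\ii$, and its squared modulus is $L^2+4^{j+2}=L^2+4L=K$.
\end{proof}

\subsection{Products of seeds}

Seeds can be multiplied within a single field, provided that their labels are orthogonal.

\begin{lem}\label{lem:product}
Let $V,V'\subseteq\F_q$ be subspaces that are orthogonal for the form $\tr(xy)$.
Suppose there are Hadamard seeds of orders $K$ and $K'$ with labels in $V$ and $V'$, respectively.
Then there is a Hadamard seed of order $KK'$ with labels in $V+V'$.
\end{lem}
\begin{proof}
Let the two seeds be $W$ and $W'$, with labels $\lambda_h$ and $\lambda'_{h'}$.
Give column $(h,h')$ of $W\otimes W'$ the label $\lambda_h+\lambda'_{h'}$.
By \eqref{eq:chi}, we have $\chi_\beta(\lambda_h+\lambda'_{h'})=\chi_\beta(\lambda_h)\chi_\beta(\lambda'_{h'})$.
Hence the matrix in Definition~\ref{dfn:seed}(ii) is $E(\beta)\otimes E'(\beta)$, whose entries have modulus $\sqrt{KK'}$.
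\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mub}]
Set $m=n-2J-4s$, so that $m\geqslant4J+7s$.
Choose disjoint subsets of the self-dual basis of sizes $4j_1+7,\dots,4j_s+7$.
Their spans are pairwise orthogonal.
By Lemma~\ref{lem:hadseed} and Lemma~\ref{lem:product}, there is a Hadamard seed of order $K=2^{2J+4s}k$.
Since $Kq=k\cdot2^n$, Corollary~\ref{cor:mub} gives $B(k\cdot2^n)\geqslant2^m+1$.
The first assertion of the theorem is the case $s=j_1=1$.
\end{proof}

\subsection{Limits of the construction}

We finish by showing that seeds can produce neither unbiased bases in dimension $3\cdot2^n$ nor, through real seeds, a real analogue of Theorem~\ref{thm:mub}.

\begin{prop}\label{prop:limit}
Suppose there is a seed with $M=K$.
Then no prime congruent to $3$ modulo $4$ divides $K$.
If the seed is real, then $K$ is a power of $4$.
\end{prop}
\begin{proof}
Scale $W$ so that $\nu=1$.
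Then $E(\beta)$ is unitary, and so $\rho^2=1/K$.
Write $E(\beta)_{11}=\sum_{\lambda\in\F_q}p_\lambda\chi_\beta(\lambda)$, where $p_\lambda$ is the sum of $W_{1h}^2$ over the columns with label $\lambda$.
We have $\sum p_\lambda=1$, and averaging $|E(\beta)_{11}|^2$ over $\beta$ gives $\sum p_\lambda^2=1/K$.
At most $K$ of the $p_\lambda$ are nonzero.
By the equality case of the Cauchy--Schwarz inequality, the labels are distinct and $p_\lambda=1/K$ for each label $\lambda$.

Hence $\omega(\beta)\coloneqq KE(\beta)_{11}$ is a Gaussian integer of norm $K$, and
\[
\sum_{\beta\in\F_q}\omega(\beta)(-1)^{\tr(\beta\lambda_1)}=\ii^{-T(\lambda_1)}q.
\]
A prime congruent to $3$ modulo $4$ that divides $K$ would divide every $\omega(\beta)$ and therefore $q$, which is impossible.
If the seed is real, then $\omega(\beta)=\pm\sqrt K$ is an integer, and the same identity shows that $\sqrt K$ divides $q$.
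\end{proof}

The smallest odd part covered by neither Theorem~\ref{thm:mub} nor Proposition~\ref{prop:limit} is $13$.
We do not know whether $B(k\cdot2^n)$ grows linearly in $2^n$ for every fixed $k$.

\end{document}
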